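\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{thmint}{Theorem}
\renewcommand{\thethmint}{\Alph{thmint}}
\newtheorem{corint}[thmint]{Corollary}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\la}{\lambda}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\uc}{\mathrm{uc}}
\DeclareMathOperator{\supp}{supp}
\allowdisplaybreaks

\begin{document}

\title[The hereditary scalar-plus-compact property]{A uniformly convex Banach space with the hereditary scalar-plus-compact property}
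\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a uniformly convex Banach space with a basis such that every bounded operator from a subspace into a quotient is a compact perturbation of a multiple of the canonical map. Thus the scalar-plus-compact property can hold in a reflexive space, and in all of its subspaces at once. The same method gives a space with this property that has a shrinking basis and no infinite dimensional reflexive subquotient. As an application, we obtain an infinite dimensional Banach space whose space of bounded operators is reflexive.
\end{abstract}

\maketitle

\section{Introduction}

A Banach space has the scalar-plus-compact property if every bounded operator on it is a compact perturbation of a multiple of the identity. Lindenstrauss \cite{L} asked whether an infinite dimensional space can have this property. The hereditarily indecomposable (HI) space of Gowers and Maurey \cite{GM} comes close, with strictly singular perturbations in place of compact ones. However, that space and some of its subspaces carry strictly singular non-compact operators (\cite{G2}, \cite{AS}), and the same is true under rather general conditions on spreading models (\cite{AOST}, \cite{S}).

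Two methods of controlling such operators are known. The first uses $\mathcal{L}_\infty$-structure. It gave the solution of Lindenstrauss' problem by Argyros and Haydon \cite{AH} and, later, a solution with no reflexive subspace \cite{AM3}. These spaces are not reflexive, and the arguments do not pass to their subspaces.

The second method is saturation under constraints. In the reflexive space of Argyros and Motakis from \cite{AM1}, a product of three strictly singular operators on any subspace is compact. In \cite[Theorems 1 and 2]{AM2} they reduced three to two, both for a reflexive HI space and for an HI space with a shrinking basis and no reflexive subspace. Every infinite dimensional subspace of these spaces still carries strictly singular non-compact operators.

This leaves two questions. Is there a reflexive space with the scalar-plus-compact property \cite{AH}? Is there a space $X$ such that every operator from a subspace into $X$ is a multiple of the inclusion plus a compact operator \cite{S}? To our knowledge both have remained open. We answer them affirmatively, in both settings of \cite{AM2} as far as the second question is concerned.

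The construction starts from a norm on $c_{00}$ described by the implicit formulas
\begin{gather*}
\|x\|_j=\frac1{2^j}\sup\sum_{r=1}^d\big\|x|_{[k_r,k_{r+1})}\big\|_{\geqslant k_r},\\
\|x\|_{\geqslant k}=\max\Big\{\|x\|_\infty,\ \sup\Big(\sum_{s\in\F}|s(x)|^2\Big)^{1/2}\Big\},\qquad \|x\|=\|x\|_{\geqslant1}.
\end{gather*}
The first supremum is over the Schreier sets $\{k_1<\dots<k_d\}\in\Sc_j$. The second is over families $\F$ of special functionals with pairwise disjoint sets of weights, all at least $k$.

Because the weights $2^{-j}$ are geometric, the norm of a special convex combination of order $j$ is comparable to $2^{-j}$ on a subsequence of \emph{every} normalized weakly null sequence, as in Tsirelson space. Because of the constraint ``$\geqslant k_r$'' and the $\ell_2$-sum, such a combination is normed only by weights close to $j$. Hence exact pairs can be built on any weakly null sequence, without losing the action of a given operator on it. This is what turns strict singularity into compactness.

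Most of the ingredients are borrowed. Saturation under constraints goes back to Odell and Schlumprecht \cite{OS}, and constraints by increasing weights were introduced in \cite{AM4}. The coding is that of \cite{MR} and \cite{GM}. The $\ell_2$-sums of special functionals are those of Gowers \cite{G1}, after James \cite{J}, and Section \ref{sec tail} adapts the tree arguments of \cite{Ha} and \cite{AI}. Treating the reflexive and non-reflexive cases together, through subtrees of one universal tree, is taken from \cite{AM2}. Obtaining uniform convexity by complex interpolation, with coded analytic functions, is an idea of Ferenczi \cite{F1}. What is new is the way these are combined and the resulting estimates for arbitrary weakly null sequences.

The scalar field $\K$ is $\R$ or $\mathbb{C}$. Subspaces are closed, operators are bounded, and a subquotient is a quotient of a subspace.

\begin{thmint}\label{a}
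There is a Banach space $\X_\uc$ with the following properties.
\begin{itemize}
\item[(i)] It is infinite dimensional, uniformly convex and uniformly smooth, and it has a bimonotone Schauder basis.
\item[(ii)] Let $Y$, $Y'$ be subspaces of $\X_\uc$ and let $Q:\X_\uc\to\X_\uc/Y'$ be the quotient map. For every operator $T:Y\to\X_\uc/Y'$ there is $\la\in\K$ such that $T-\la Q|_Y$ is compact.
\item[(iii)] Every infinite dimensional subquotient is HI and has the scalar-plus-compact property. In particular, all strictly singular operators on it are compact.
\item[(iv)] Every non-scalar operator on an infinite dimensional subquotient has a non-trivial closed hyperinvariant subspace.
\end{itemize}
The dual of $\X_\uc$ has the same properties.
\end{thmint}

\begin{thmint}\label{b}
There is a Banach space $\X_\U$ with the following properties.
\begin{itemize}
\item[(i)] It has an infinite bimonotone shrinking Schauder basis and no infinite dimensional reflexive subquotient.
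\item[(ii)] It satisfies (ii), (iii) and (iv) of Theorem \ref{a}.
\item[(iii)] Every operator from a subspace of $\X_\U^*$ into $\X_\U^*$ is a multiple of the inclusion plus a compact operator.
\end{itemize}
\end{thmint}

These theorems strengthen items (i), (iii), (v) and (vi) of the two main theorems of \cite{AM2}. The number of strictly singular factors needed for compactness drops from two to one, and block subspaces are replaced by arbitrary subquotients. The other two items in \cite{AM2} assert the presence of several types of spreading models and of many strictly singular operators; our spaces are designed to avoid these features. A space all of whose infinite dimensional subquotients are HI was first obtained in \cite{F2}.

If $Y$ is infinite dimensional and has the approximation property, then the space $\mathcal{L}(Y)$ of operators on $Y$ is not reflexive \cite{Ho}. Whether this holds without the approximation property is an old question. Since our results apply to all subspaces, they give a negative answer.

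\begin{corint}\label{c}
There is an infinite dimensional, separable, uniformly convex Banach space $Y$ such that $\mathcal{L}(Y)$ is reflexive.
\end{corint}

\section{The norming sets}\label{sec norming}

We define two sequences of norming sets: $W_j$ consists of functionals of weight $j$, and $V_k$ of functionals built from weights at least $k$. To prove both theorems at once, we allow the coordinates of a vector to be functions. For Theorem \ref{b}, and for a reflexive space satisfying (ii)--(iv) of Theorem \ref{a}, scalar coordinates suffice.

\subsection{The Schreier families}
For families $\mathcal{A}$, $\mathcal{B}$ of finite subsets of $\N$, let $\mathcal{A}*\mathcal{B}$ consist of the unions of sets $F_1<\dots<F_d$ in $\mathcal{B}$ whose minima form a set in $\mathcal{A}$. Let $\Sc_0=\{F:\#F\leqslant1\}$, $\Sc_1=\{F:\#F\leqslant\min F\}$ and $\Sc_{n+1}=\Sc_1*\Sc_n$; all of these contain $\varnothing$. We use the following standard facts (\cite{AA}, \cite[Section 2.1]{AM2}). The families $\Sc_n$ increase with $n$. They are hereditary, and spreading, i.e.\ stable under moving elements to the right. No infinite set has all its finite subsets in one $\Sc_n$. Finally, $\Sc_n*\Sc_m=\Sc_{n+m}$.

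\subsection{The coefficients}
Let $\Omega$ be either $\{1\}$ with unit mass (the \emph{scalar case}), or the right half of the unit circle with the normalized Lebesgue measure of the circle (the \emph{arc case}). If $\K=\R$, all function spaces on $\Omega$ or on the circle consist of the functions satisfying $\varphi(\bar\zeta)=\overline{\varphi(\zeta)}$. This condition is stable under products and makes integrals real. In the scalar case $L_2(\Omega)=\K$.

Let $U$ be the closed unit ball of $L_\infty(\Omega)$, and let $c_{00}(\Omega)$ be the space of finitely supported sequences in $L_2(\Omega)$. For $f,x\in c_{00}(\Omega)$ set
\[
f\cdot x=\sum_nf(n)x(n),\qquad f(x)=\int_\Omega f\cdot x,\qquad [f,x]=\int_\Omega|f\cdot x|=\max_{\psi\in U}|(\psi f)(x)|.
\]
In the scalar case $[f,x]=|f(x)|$. We write $\|x\|_\infty$ and $\|x\|_{\ell_1}$ for the maximum and the sum of the numbers $\|x(n)\|_{L_2}$. The restriction of $x$ to an interval $E$ of $\N$ is $Ex$. The notation $k\leqslant x<k'$ means $\supp x\subset[k,k')$, and we use the same notation for sets.

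Let $D\subset c_{00}(\Omega)$ be the countable set of sequences with entries in a fixed countable dense subset of $L_2(\Omega)$ that contains $0$.

\subsection{The universal tree and its subtrees}
Put $L=\{4^n:n\geqslant1\}$. Consider the finite sequences $t=((j_k,E_k,f_k))_{k=1}^d$ in which $j_k\in L$, $E_k$ is a non-empty finite interval with $j_k\leqslant E_k$, and $f_k\in D$ is supported in $E_k$. Fix an injection $\sigma$ from this countable set into $L$ with $\sigma(t)>\max E_d$.

The sequence $t$ is \emph{special} if $j_{k+1}=\sigma(t|k)$ for all $k<d$, where $t|k$ is the initial part of length $k$. The $j_k$ are the \emph{weights} of $t$; they satisfy $j_k\leqslant E_k<j_{k+1}$. The injectivity of $\sigma$ gives the following.

\begin{rmk}\label{tree like}
If two special sequences have a common weight that is the first weight of neither, then they coincide before that weight.
\end{rmk}

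Let $\U$ be the tree of all special sequences, and let $\T_0$ be the subtree of those with $\{j_1,\dots,j_d\}\in\Sc_{j_1}$. The tree $\T_0$ is well founded. We fix a tree $\T$, closed under taking initial parts, with $\T_0\subset\T\subset\U$.

\subsection{The sets $W_j$ and $V_k$}
Given sets $W_j\subset c_{00}(\Omega)$, call $t\in\T$ \emph{active} if $f_k\in W_{j_k}$ for all $k$. A \emph{segment} is a functional of one of the following two kinds, always considered together with its representation.
\begin{itemize}
\item An element of some $W_j$. It has one term, of weight $j$.
\item A sum $\sum_{k=a}^dEf_k$, where $t=((j_k,E_k,f_k))_{k=1}^d$ is active, $1\leqslant a\leqslant d$ and $E$ is an interval. Its terms are the $Ef_k$, with weights $j_k$. We say that it is drawn from $t$.
\end{itemize}
A \emph{disjoint family} is a finite family of segments with pairwise disjoint sets of weights.

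\begin{dfn}\label{norming sets}
The sets $W_j$ and $V_k$, $j,k\geqslant1$, are the smallest convex subsets of $c_{00}(\Omega)$ with the following properties.
\begin{itemize}
\item[(i)] $V_k$ contains every $f$ with $\#\supp f\leqslant1$ and $\|f\|_\infty\leqslant1$.
\item[(ii)] $W_j$ contains $2^{-j}\sum_{r=1}^dg_r$ whenever $\{k_1<\dots<k_d\}\in\Sc_j$, $g_r\in V_{k_r}$ and $k_r\leqslant g_r<k_{r+1}$, where $k_{d+1}=\infty$.
\item[(iii)] $V_k$ contains $\sum_{s\in\F}\la_s\psi_ss$ whenever $\F$ is a disjoint family with all weights at least $k$, $\psi_s\in U$, $\la_s\geqslant0$ and $\sum\la_s^2\leqslant1$.
\end{itemize}
We denote by $W_{j,K}$ the convex hull of the functionals in (ii) with $k_1\geqslant K$.
\end{dfn}

The sets are obtained by applying the rules countably many times, and $W_j$, $V_k$ are the convex hulls of the functionals listed. Induction shows that $W_j$, $W_{j,K}$ and $V_k$ are stable under restriction to intervals and under multiplication by $U$. It also shows that $\|f\|_\infty\leqslant2^{-j}$ on $W_j$ and $\|g\|_\infty\leqslant1$ on $V_k$. Clearly $V_{k+1}\subset V_k$ and $W_j\subset V_j$.

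\begin{rmk}\label{dense}
The convex set $W_j$ contains all $f$ with $\|f\|_{\ell_1}\leqslant2^{-j}$. Hence an element of $W_j$ supported in a finite interval $E$ can be approximated in $\|\cdot\|_{\ell_1}$ by elements of $D\cap W_j$ supported in $E$.
\end{rmk}

For a segment $s$ and $A\subset\N$, let $s^A$ be the sum of the terms of $s$ with weights in $A$. If $A$ is an interval, then $s^A$ is zero or a segment. A \emph{branch} is an infinite sequence $((j_k,E_k,f_k))_k$ whose initial parts are all active nodes of $\T$. We identify it with the formal sum $b=\sum_kf_k$. For active nodes $t$ and branches $b$ we define $t^A$ and $b^A$ in the same way. If $\T$ is well founded, there are no branches.

\subsection{The norm}
Let $\|x\|_j$, $\|x\|_{j,K}$ and $\|x\|_{\geqslant k}$ be the suprema of $[f,x]$ over $f$ in $W_j$, $W_{j,K}$ and $V_k$, respectively. Set
\[
\|x\|=\|x\|_{\geqslant1},\qquad \|f\|^*=\sup\{[f,x]:\|x\|\leqslant1\}.
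\]
None of these quantities increases under restriction to an interval or multiplication by $U$. Both $\|\cdot\|$ and $\|\cdot\|^*$ lie between $\|\cdot\|_\infty$ and $\|\cdot\|_{\ell_1}$. We have
\begin{equation}\label{formula}
\|x\|_{\geqslant k}=\max\Big\{\|x\|_\infty,\ \sup_\F\Big(\sum_{s\in\F}[s,x]^2\Big)^{1/2}\Big\},
\end{equation}
where $\F$ runs over the disjoint families with weights at least $k$. In particular, $\sum_j\|x\|_j^2\leqslant\|x\|^2$, and $\|s\|^*\leqslant1$ for every segment $s$.

\begin{lem}\label{basic}
Let $K\leqslant x$.
\begin{itemize}
\item[(i)] If $\F$ is a disjoint family and $A\subset[1,K)$, then $\sum_{s\in\F}[s^A,x]^2\leqslant\sum_{i\in A}\|x\|_i^2$.
\item[(ii)] $\|x\|_i\leqslant2^{-i}\|x\|+\|x\|_{i,K}$ for all $i$.
\item[(iii)] $\|x\|\leqslant\frac52\big(\|x\|_{\geqslant K}+(\sum_{i<K}\|x\|_{i,K}^2)^{1/2}\big)$.
\end{itemize}
\end{lem}

\begin{proof}
Each term of a segment is supported below the weight of the next term. So among the terms of weight less than $K$, only the last can meet $\supp x$. This gives (i). Similarly, in Definition \ref{norming sets}(ii) at most one $g_r$ with $k_r<K$ meets $\supp x$, which gives (ii). By \eqref{formula}, (i) and (ii),
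\[
\|x\|\leqslant\|x\|_{\geqslant K}+\Big(\sum_{i<K}\|x\|_i^2\Big)^{1/2}\leqslant\|x\|_{\geqslant K}+\Big(\sum_{i<K}\|x\|_{i,K}^2\Big)^{1/2}+\frac{\|x\|}{\sqrt3}.
\]
Since $(1-3^{-1/2})^{-1}<5/2$, (iii) follows.
\end{proof}

\section{Special convex combinations and norm estimates}\label{sec scc}

Integers $p_1<p_2<\cdots$ are \emph{markers} for a sequence $(x_n)_n$ of vectors or sets if $p_n\leqslant x_n<p_{n+1}$ for all $n$. When we pass to a subsequence, each term keeps its marker.

\begin{dfn}
Positive numbers $(a_n)_{n\in F}$ form a $(j,\e)$-\emph{special convex combination} (s.c.c.) on $(p_n)_n$ if $\sum a_n=1$, $\{p_n:n\in F\}\in\Sc_j$, and $\sum_{p_n\in G}a_n\leqslant\e$ for every $G\in\Sc_{j-1}$.
\end{dfn}

The repeated averages of \cite{AMT} are examples. We include the proof because we need the last assertion below.

\begin{lem}\label{averages}
Let $j\geqslant1$ and suppose that $p_{n+1}\geqslant2p_n$ for all $n$. There is a $(j,j/p_1)$-s.c.c. $(a_n)_{n=1}^d$ on $(p_n)_n$. It is given by a rule in which $a_n$, and whether $n=d$, depend only on $j$ and $p_1,\dots,p_n$.
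\end{lem}

\begin{proof}
For $j=1$ take $d=p_1$ and $a_n=1/p_1$. For $j+1$, take $p_1$ consecutive combinations of order $j$ and multiply each by $1/p_1$. The support is in $\Sc_{j+1}$, and the last assertion is preserved.

Let $G\in\Sc_j$ be contained in the support. Let $q$ be the largest marker of the first combination that $G$ meets. Then $G$ is a union of at most $q$ members of $\Sc_{j-1}$. The $i$-th combination after that one starts at a marker at least $2^iq$, so it gives $G$ mass at most $j2^{-i}$. The total mass of $G$ is therefore at most $(1+j)/p_1$.
\end{proof}

\begin{dfn}
A sequence $(x_n)_n$ satisfies the $(K,\de)$-\emph{tail estimate} if
\[
\sum_nc_n[g,x_n]\leqslant\de\|c\|_{\ell_1}+20\|c\|_{\ell_2}
\]
for all $g\in V_K$ and all finitely supported non-negative $c=(c_n)_n$.
\end{dfn}

Suppose that the $x_n$ are successive and have norm at most $10$. Then the inequality holds for the functionals in Definition \ref{norming sets}(i). By convexity, it is enough to verify it with $[g,x_n]$ replaced by $\sum_{s\in\F}\la_s[s,x_n]$, for $\F$ and $(\la_s)$ as in Definition \ref{norming sets}(iii).

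\begin{lem}\label{scc}
Let $(x_n)_{n=1}^d$ have markers $p_n\geqslant K$, and let $\|x_n\|\leqslant10$. Let $(a_n)_{n=1}^d$ be a $(j,\e)$-s.c.c. on these markers with $\e\leqslant1$, let $u_n\in U$, and put $x=\sum a_nu_nx_n$.
\begin{itemize}
\item[(i)] If $(x_n)_n$ satisfies the $(K,\de)$-tail estimate, then $\|x\|_{\geqslant K}$ and $\|x\|_{i,K}$, for $i<j$, are at most $\de+40\sqrt\e$.
\item[(ii)] For $i\geqslant j$ we have $\|x\|_i\leqslant2^{1-j}\max_n\|x_n\|_{i-j+1}+20\e$.
\end{itemize}
\end{lem}

\begin{proof}
Put $p_{d+1}=\infty$. Say that $G\in\Sc_{j-1}$ \emph{cuts} $n$ if $G$ meets the open interval $(p_n,p_{n+1})$. If $n_1<\dots<n_c$ are the cut indices, then $\{p_{n_2},\dots,p_{n_c}\}$ is a spread of a subset of $G$. Hence the cut indices have total mass at most $2\e$. They contribute at most $20\e$ to $[f,x]$ whenever $\|f\|^*\leqslant1$.

(i) The bound for $\|x\|_{\geqslant K}$ follows from $\|a\|_{\ell_2}\leqslant\sqrt\e$. Let $i<j$, and let $f=2^{-i}\sum g_r$ be as in Definition \ref{norming sets}(ii) with $k_1\geqslant K$. Take $G=\{k_r\}_r$. Let $I_r$ be the set of uncut $n$ with $k_r\leqslant p_n<k_{r+1}$. For $n\in I_r$ only $g_r$ acts on $x_n$, and $f$ does not act on the remaining uncut vectors.

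For non-empty $I_r$, let $m_r=\sum_{n\in I_r}a_n$ and let $n_r\in I_r$ maximize $a_n$. Since $p_{n_r}\geqslant k_r$, the set $\{p_{n_r}\}_r$ is in $\Sc_{j-1}$, so $\sum a_{n_r}\leqslant\e$. As $g_r\in V_K$, the uncut indices contribute at most
\[
\sum_r\big(\de m_r+20\sqrt{m_ra_{n_r}}\big)\leqslant\de+20\sqrt\e.
\]

(ii) Let $f\in W_i$ be as in Definition \ref{norming sets}(ii). Since $\Sc_i=\Sc_{j-1}*\Sc_{i-j+1}$, we can write $f=2^{1-j}\sum_lf_l$, where the $f_l\in W_{i-j+1}$ have markers forming a set $G\in\Sc_{j-1}$. If $G$ does not cut $n$, then at most one $f_l$ acts on $x_n$, and so $[f,x_n]\leqslant2^{1-j}\|x_n\|_{i-j+1}$.
\end{proof}

The next lemma is the corresponding estimate for functionals. Its constant does not depend on $j$.

\begin{lem}\label{dual}
Let $E_1<E_2<\cdots$ be finite intervals and let $h_n$ be supported in $E_n$, with $\|h_n\|^*\leqslant1$. After passing to a subsequence, there are markers $(p_n)_n$ for $(E_n)_n$ such that
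\[
2^{-j}\sum_{n\in F}u_nh_n\in12V_j
\]
whenever $j\geqslant1$, $\{p_n:n\in F\}\in\Sc_j$ and $u_n\in U$.
\end{lem}

\begin{proof}
Let $K_n=\min E_n$. Let $C_n$ be the set of restrictions to $E_n$ of the functionals $g+\sum_{i<K_n}\la_iw_i$, where $g\in V_{K_n}$, $w_i\in W_{i,K_n}$, $\la_i\geqslant0$ and $\sum\la_i^2\leqslant1$. This is a convex balanced neighbourhood of $0$ in the Hilbert space of sequences supported in $E_n$. Its support function is the expression in parentheses in Lemma \ref{basic}(iii). By the Hahn--Banach theorem, $h_n\in\frac52\overline{C_n}\subset3C_n$. Write accordingly
\[
h_n=3g_n+3\sum_{i<K_n}\la_{n,i}w_{n,i},
\]
with all functionals supported in $E_n$.

Pass to a subsequence along which $\la_{n,i}$ converges for every $i$, and put $\mu_i=\lim_n\la_{n,i}+2^{-i}$. Then $\|\mu\|_{\ell_2}\leqslant2$. Choose a further subsequence inductively so that, with $p_1=1$ and $p_n=\max E_{n-1}+1$, we have $\la_{n,i}\leqslant\mu_i$ for $i<p_n$. Then
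\[
h_n=6g_n'+3\sum_{i<p_n}\la_{n,i}w_{n,i},\qquad g_n'=\frac12\Big(g_n+\sum_{p_n\leqslant i<K_n}\la_{n,i}w_{n,i}\Big)\in V_{p_n}.
\]

Given $j$, $F$ and $(u_n)$, we have $2^{-j}\sum_{n\in F}u_ng_n'\in W_j\subset V_j$. We claim that, for each $i$,
\[
v_i=2^{-j}\sum_{n\in F,\ p_n>i}\frac{\la_{n,i}}{\mu_i}u_nw_{n,i}\in W_{i+j}.
\]
By convexity we may assume that each $w_{n,i}$ is as in Definition \ref{norming sets}(ii), with its set $\{k_r\}_r\in\Sc_i$ contained in $E_n$. The union of these sets lies in $\Sc_j*\Sc_i=\Sc_{i+j}$, which proves the claim. Only finitely many $v_i$ are non-zero and their weights are distinct, so $\sum\mu_iv_i\in2V_j$. The result follows.
\end{proof}

\section{The tail estimate}\label{sec tail}

We show that tail estimates are available for essentially arbitrary block sequences, that is, sequences of successive vectors. A block sequence $(x_n)_n$ is \emph{branch-null} if $[b,x_n]\to0$ for every branch $b$. The condition is void when $\T$ is well founded.

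\begin{prp}\label{tail}
Let $(x_n)_n$ be a branch-null block sequence with $\|x_n\|\leqslant1$. After passing to a subsequence, the following hold.
\begin{itemize}
\item[(i)] There is $\mu\in\ell_2$ with $\|\mu\|_{\ell_2}\leqslant8/5$ such that, for each $i$, $\|x_n\|_i\leqslant\mu_i$ for all large $n$.
\item[(ii)] For every $\de>0$, the $(K,\de)$-tail estimate holds for all large $K$.
\end{itemize}
\end{prp}

\begin{proof}
Assume that $\lim_n\|x_n\|_i$ exists for all $i$, and put $\mu_i=\lim_n\|x_n\|_i+2^{-i}$. Then $\|\mu\|_{\ell_2}\leqslant1+3^{-1/2}<8/5$, and (i) holds. Choose inductively a subsequence and successive intervals $J_n=[q_n,q_n')$ such that
\begin{equation}\label{windows}
q_n\leqslant x_n,\qquad \|x_n\|_i\leqslant\mu_i\ \text{ for }i<q_n,\qquad 2^{1-q_n'}\|x_n\|_{\ell_1}\leqslant2^{-n}.
\end{equation}
These conditions pass to further subsequences.

\emph{Claim.} For every $\eta\in(0,1)$ and every infinite $M\subset\N$ there is an infinite $M'\subset M$ such that each segment $s$ satisfies $[s^{J_n},x_n]\geqslant\eta$ for at most two $n\in M'$.

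Call a pair $m<n$ \emph{bad} if there are an active node $t$ and a segment $s$ drawn from $t$ with
\[
[t^{J_m},x_m]\geqslant\eta\quad\text{and}\quad[s^{J_n},x_n]\geqslant\eta.
\]
Suppose that a segment $s$ satisfies the inequality in the claim at three indices $l<m<n$. Then $s$ is drawn from some $t$, it has weights before and after $J_m$, and its restricting interval contains $\supp x_m$. Hence $[t^{J_m},x_m]=[s^{J_m},x_m]$, and $(m,n)$ is bad. By Ramsey's theorem, it suffices to rule out an infinite set $M'$ all of whose pairs are bad.

Assume that $M'$ is such a set, and fix $n\in M'$. For $m<n$ in $M'$ choose witnesses $t_m$, $s_m$, and let $A_m\neq\varnothing$ be the set of weights of $s_m^{J_n}$. Choose a maximal collection of indices $m$ with pairwise disjoint sets $A_m$. By \eqref{formula} it has at most $R=\lfloor\eta^{-2}\rfloor$ members.

Every $A_m$ meets $A_{m'}$ for some $m'$ in this collection. The common weight lies in $J_n$, so it is the first weight of neither $t_m$ nor $t_{m'}$. By Remark \ref{tree like}, $t_{m'}^{J_m}=t_m^{J_m}$. Thus there are active nodes $t_{n,1},\dots,t_{n,R}$ such that
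\[
\max_{\rho\leqslant R}\,[t_{n,\rho}^{J_m},x_m]\geqslant\eta\qquad\text{for all }m<n\text{ in }M'.
\]

Fix a free ultrafilter on $M'$, and say ``for most $n$'' with respect to it. There are $\rho\leqslant R$ and an infinite $M''\subset M'$ such that, for each $m\in M''$, we have $[t_{n,\rho}^{J_m},x_m]\geqslant\eta$ for most $n$. Let $B$ be the set of integers that are weights of $t_{n,\rho}$ for most $n$. Since the $J_m$ are finite, $B$ meets $J_m$ for all $m\in M''$, so $B$ is infinite.

If $j\in B$ and $j>\min B$, then for most $n$ the part of $t_{n,\rho}$ before the weight $j$ is $\sigma^{-1}(j)$. These nodes therefore form an infinite chain. They define a branch $b$ with $[b^{J_m},x_m]\geqslant\eta$ for all $m\in M''$.

On the other hand, let $i(m)$ be the largest weight of $b$ below $q_m$. The terms of $b$ of smaller weight do not meet $x_m$. By \eqref{windows}, for large $m$,
\[
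[b^{J_m},x_m]\leqslant[b,x_m]+\mu_{i(m)}+2^{-m}.
\]
The right side tends to zero. This contradiction proves the claim.

Apply the claim repeatedly, choosing one term at a time. We obtain a subsequence such that, for every $l$ and every segment $s$,
\begin{equation}\label{two}
[s^{J_n},x_n]\geqslant2^{-l}/q_l'\quad\text{for at most two }n>l.
\end{equation}
Let $\F$ be a disjoint family with weights at least $K$, and let $\la_s\geqslant0$ with $\sum\la_s^2\leqslant1$. By Lemma \ref{basic}(i) and \eqref{windows},
\begin{equation}\label{split}
\sum_s\la_s[s,x_n]\leqslant\Big(\sum_{i\geqslant K}\mu_i^2\Big)^{1/2}+\sum_s\la_s[s^{J_n},x_n]+2^{-n}.
\end{equation}

To estimate the middle sum, discard the segments that have no weight in any $J_n$. For each other $s$, let $l(s)$ be the least $n$ such that $s$ has a weight in $J_n$. Let $N_s$ consist of $l(s)$ and the exceptional indices in \eqref{two} for $l=l(s)$. Then $\#N_s\leqslant3$.

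At most $q_l'$ segments have $l(s)=l$, and there are none unless $q_l'>K$. Using \eqref{formula} for the segments with $n\in N_s$, we obtain
\[
\sum_s\la_s[s^{J_n},x_n]\leqslant\Big(\sum_{s:\,n\in N_s}\la_s^2\Big)^{1/2}+\sum_{l:\,q_l'>K}2^{-l}.
\]
Insert this in \eqref{split}, multiply by $c_n$ and sum. The Cauchy--Schwarz inequality gives
\[
\sum_nc_n\sum_s\la_s[s,x_n]\leqslant\bigg(\Big(\sum_{i\geqslant K}\mu_i^2\Big)^{1/2}+\sum_{l:\,q_l'>K}2^{-l}\bigg)\|c\|_{\ell_1}+(\sqrt3+1)\|c\|_{\ell_2}.
\]
The coefficient of $\|c\|_{\ell_1}$ tends to zero as $K\to\infty$.
\end{proof}

\section{Exact vectors and dependent sequences}\label{sec exact}

In this section we build exact vectors on arbitrary branch-null sequences and combine them along a special sequence. The main result is Proposition \ref{main}.

\begin{dfn}
A vector $z$ is $(j,\eta)$-\emph{exact} if $\|z\|\leqslant10$ and there is $K$ with $2j\leqslant K\leqslant z$ such that
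\[
\|z\|_{\geqslant K}\leqslant\eta\qquad\text{and}\qquad\sum_{i<K,\ i\notin[j,2j)}\|z\|_{i,K}^2\leqslant\eta^2.
\]
\end{dfn}

\begin{lem}\label{exact exist}
Let $(x_n)_n$ be a sequence with markers $(p_n)_n$ and $\|x_n\|\leqslant1$ that satisfies (i) and (ii) of Proposition \ref{tail}. Let $0<\eta<1$. For every sufficiently large $j$ there are $P$ and $\e>0$ with the following property. The vector
\[
z=2^j\sum_{n\in F}a_nu_nx_n
\]
is $(j,\eta)$-exact whenever $u_n\in U$ and $(a_n)_{n\in F}$ is a $(j,\e)$-s.c.c. on markers $p_n\geqslant P$.
\end{lem}

\begin{proof}
Let $j$ satisfy $2(\sum_{i>j}\mu_i^2)^{1/2}\leqslant\eta/2$. Choose $K\geqslant2j$ for which the $(K,2^{-j}\eta/(20j))$-tail estimate holds. Then choose $\e$ with $2^j\cdot40\sqrt\e\leqslant\eta/(20K)$. Finally, choose $P\geqslant K$ so that $\|x_n\|_i\leqslant\mu_i$ whenever $i<K$ and $p_n\geqslant P$.

By Lemma \ref{scc}, the numbers $\|z\|_{\geqslant K}$ and $\|z\|_{i,K}$, $i<j$, are at most $\eta/(10j)$, and
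\[
\|z\|_{i,K}\leqslant2\mu_{i-j+1}+\frac{\eta}{20K}\qquad\text{for }j\leqslant i<K.
\]
Lemma \ref{basic}(iii) gives $\|z\|\leqslant\frac52(\frac{16}5+\frac\eta4)\leqslant10$. The $\ell_2$-norm of the numbers $\|z\|_{i,K}$ with $i<K$ and $i\notin[j,2j)$ is at most $\eta/10+\eta/20+\eta/2<\eta$.
\end{proof}

\begin{lem}\label{off window}
Let $z$ be $(j,\eta)$-exact, and let $\F$ be a disjoint family with weights at least $m$. Then
\[
\Big(\sum_{s\in\F}\big[s-s^{[j,2j)},z\big]^2\Big)^{1/2}\leqslant12\cdot2^{-m}+2\eta.
\]
\end{lem}

\begin{proof}
Let $K$ be as in the definition of exactness. By \eqref{formula}, the weights at least $K$ contribute at most $\eta$. By Lemma \ref{basic}(i) and (ii), the weights in $[m,K)\setminus[j,2j)$ contribute at most $10(\sum_{i\geqslant m}4^{-i})^{1/2}+\eta$.
\end{proof}

\begin{lem}\label{dependent}
Let $t=((j_k,E_k,f_k))_{k=1}^d$ be a special sequence. Let $z_k$ be $(j_k,\eta)$-exact vectors, supported in $E_k$, with $[f_k,z_k]\leqslant\eta$. Then for every $m$, the sequence $(z_k)_k$ satisfies the $(m,12\cdot2^{-m}+3\eta)$-tail estimate.
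\end{lem}

\begin{proof}
The intervals $I_k=[j_k,2j_k)$ are disjoint, and $I_k\cap L=\{j_k\}$. Let $\F$ be a disjoint family with weights at least $m$, and let $\la_s\geqslant0$ with $\sum\la_s^2\leqslant1$. If $s\in\F$ has one term, let $N_s$ be the set of $k$ such that its weight lies in $I_k$. Otherwise let $N_s=\{k:[s^{I_k},z_k]>\eta\}$.

We claim that $\#N_s\leqslant3$. Suppose that $\#N_s\geqslant2$. Then $s$ is drawn from an active node $t'$, with some restricting interval $E$, and $j_k$ is a weight of $s$ for every $k\in N_s$. By Remark \ref{tree like}, $t$ and $t'$ coincide before the weight $j_{\max N_s}$. So $s^{I_k}=Ef_k$ for all other $k\in N_s$. For these $k$, the interval $E$ meets $E_k$ without containing it, since $[f_k,z_k]\leqslant\eta$. There are at most two such $k$, which proves the claim.

For each $k$, at most one segment of $\F$ with several terms has a weight in $I_k$. Lemma \ref{off window} and \eqref{formula} therefore give
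\[
\sum_s\la_s[s,z_k]\leqslant12\cdot2^{-m}+3\eta+10\Big(\sum_{s:\,k\in N_s}\la_s^2\Big)^{1/2}.
\]
Multiply by $c_k$, sum, and use the Cauchy--Schwarz inequality together with $10\sqrt3\leqslant20$.
\end{proof}

We now treat vectors and functionals simultaneously. Fix a real measurable function $\gamma$ on $\Omega$, with $\gamma(\bar\zeta)=-\gamma(\zeta)$ if $\K=\R$. For $\rho>0$ put $u(\rho)=\rho^{\mathrm{i}\gamma}\in U$. In the scalar case we take $\gamma=0$, so that $u=1$. The factors $u(\rho)$ are needed only for the interpolation in Subsection \ref{sub uc}.

\begin{dfn}
A \emph{paired sequence} is a sequence $(x_n,h_n)_n$ such that $x_n$ and $h_n$ are supported in the $n$-th of a sequence of successive finite intervals, $\|x_n\|\leqslant1$, $\|h_n\|^*\leqslant1$, and $(x_n)_n$ is branch-null. Its \emph{combination} with positive coefficients $(\al_n,\be_n)_{n\in F}$, $F$ finite, is the pair
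\[
(z,f)=\Big(\sum_{n\in F}\al_nu(\al_n/\be_n)x_n,\ \sum_{n\in F}\be_nu(\be_n/\al_n)h_n\Big).
\]
The \emph{mass} of the combination is $\sum_{n\in F}\al_n\be_n$.
\end{dfn}

Note that $f\cdot z=\sum\al_n\be_n\,h_n\cdot x_n$. Since $u$ is multiplicative, a combination with coefficients $(\al_k,\be_k)$ of successive combinations of mass $\kappa$ is again a combination of the original pairs, of mass $\kappa\sum\al_k\be_k$.

\begin{lem}\label{pairs}
Let $(x_n,h_n)_n$ be a paired sequence and let $0<\eta<1$. For every sufficiently large $j$ there are combinations $(z,f)$ of mass $1/120$, using only arbitrarily large indices, such that $z$ is $(j,\eta)$-exact and $f\in W_j$.
\end{lem}

\begin{proof}
Pass to a subsequence, with markers satisfying $p_{n+1}\geqslant2p_n$, for which the conclusions of Lemma \ref{dual} and Proposition \ref{tail} hold. Use Lemmas \ref{averages} and \ref{exact exist} to choose successive combinations $(x_l',h_l')$, $l\geqslant2$, with coefficients
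\[
\al_n=2^{m_l}a_n/10,\qquad\be_n=2^{-m_l}/12.
\]
Here $(a_n)$ is an s.c.c. of order $m_l$, the $m_l$ increase and belong to $\{2\cdot4^n:n\in\N\}$, and $10x_l'$ is $(m_l,1/l)$-exact. Each of these combinations has mass $1/120$. By Lemma \ref{dual}, $h_l'\in V_{m_l}$.

Let $b$ be a branch and let $m\in\N$. For large $l$, $b$ acts on $x_l'$ as a segment with weights in $L\cap[m,\infty)$. Since $[m_l,2m_l)\cap L=\varnothing$, Lemma \ref{off window} gives $\limsup_l[b,x_l']\leqslant12\cdot2^{-m}$. Hence $(x_l')_l$ is branch-null, and $(x_l',h_l')_l$ is a paired sequence.

Pass to a subsequence of it that has markers $p_l'\leqslant m_l$ with $p_{l+1}'\geqslant2p_l'$, and that satisfies Proposition \ref{tail}. For large $j$, Lemmas \ref{averages} and \ref{exact exist} give s.c.c.'s $(a_l)$ of order $j$, arbitrarily far out, such that the combination $(z,f)$ with coefficients $(2^ja_l,2^{-j})$ has $z$ $(j,\eta)$-exact. Its mass with respect to the original pairs is $1/120$. Since $h_l'\in V_{p_l'}$, we have $f\in W_j$.
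\end{proof}

\begin{prp}\label{main}
Let $(x_n,h_n)_n$ be a paired sequence with $h_n\cdot x_n=0$ for all $n$. For every $\e>0$ there is a combination $(z,f)$ of mass $1/120$ with $\|z\|\leqslant\e$ and $\|f\|^*\leqslant2$.
\end{prp}

\begin{proof}
Fix $m$ with $40m2^{-m}\leqslant\e$, and put $\eta=2^{-m}$. Choose $j_1\in L$ so large that $40\sqrt{m/j_1}\leqslant\eta$ and Lemma \ref{pairs} applies to all $j\geqslant j_1$. We construct a special sequence starting with the weight $j_1$. At the same time we construct the s.c.c. $(a_k)_{k=1}^d$ of order $m$ that Lemma \ref{averages} associates with its weights.

Suppose that $j_1,\dots,j_k$ are known. They determine $a_k$. By Lemma \ref{pairs}, choose a combination $(z_k,g_k)$ of mass $1/120$ such that $z_k$ is $(j_k,\eta)$-exact, $g_k\in W_{j_k}$, and all the pairs used in it lie in a finite interval $E_k\geqslant j_k$. By Remark \ref{dense}, choose $f_k\in D\cap W_{j_k}$, supported in $E_k$, with
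\[
\|f_k-u(1/a_k)g_k\|_{\ell_1}\leqslant2^{-k}\eta/10.
\]
Since $g_k\cdot z_k=0$, we have $[f_k,z_k]\leqslant\eta$. If $k=d$, stop. Otherwise put $j_{k+1}=\sigma(((j_i,E_i,f_i))_{i\leqslant k})$.

We have $\{j_1,\dots,j_d\}\in\Sc_m\subset\Sc_{j_1}$, so the resulting sequence is an active node of $\T$. Therefore $\|\sum f_k\|^*\leqslant1$. The pair
\[
z=\sum_{k=1}^da_ku(a_k)z_k,\qquad f=\sum_{k=1}^du(1/a_k)g_k
\]
is a combination of mass $1/120$, and $\|f\|^*\leqslant2$.

By Lemma \ref{dependent}, $(z_k)_k$ satisfies the $(m,15\cdot2^{-m})$-tail estimate. Apply Lemma \ref{scc}(i) with markers $j_k$ and with $j=K=m$. It shows that $\|z\|_{\geqslant m}$ and $\|z\|_{i,m}$, $i<m$, are at most $16\cdot2^{-m}$. By Lemma \ref{basic}(iii), $\|z\|\leqslant40m2^{-m}\leqslant\e$.
\end{proof}

\section{The spaces $\X_\T$ and $\X_\uc$}\label{sec spaces}

We now define the spaces and check that they have the following property, from which all the results on operators will be deduced.

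\begin{dfn}
A Banach space $\X$ has \emph{property} (D) if it has a bimonotone shrinking basis, $\X^*$ does not contain $\ell_1$, and the following holds. Let $x_n\in\X^*$ and $h_n\in\X$ be supported in the $n$-th of a sequence of successive finite intervals. Suppose that both sequences are seminormalized and weakly null, and that $h_n(x_n)=0$. Then there is no constant $C$ such that
\begin{equation}\label{diagonal}
\Big|\sum a_nb_n\Big|\leqslant C\Big\|\sum a_nx_n\Big\|\,\Big\|\sum b_nh_n\Big\|
\end{equation}
for all finitely supported scalar sequences $(a_n)$ and $(b_n)$.
\end{dfn}

\subsection{The spaces $\X_\T$}
Consider the scalar case. Let $X_\T$ and $\X_\T$ be the completions of $c_{00}$ under $\|\cdot\|$ and $\|\cdot\|^*$, respectively. The unit vectors form a bimonotone basis of each.

\begin{prp}\label{XT}
The space $\X_\T$ has property (D), and $\X_\T^*=X_\T$. If $\T$ is well founded, then $\X_\T$ is reflexive.
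\end{prp}

\begin{proof}
By Lemma \ref{dual} with $j=1$, every bounded block sequence in $\X_\T$ has convex combinations of arbitrarily small norm. So the basis is shrinking and $\X_\T^*=X_\T$.

By Proposition \ref{tail} and Lemmas \ref{averages} and \ref{exact exist}, every bounded branch-null block sequence in $X_\T$ also has convex combinations of arbitrarily small norm. If $\T$ is well founded, it follows that the basis of $X_\T$ is shrinking too, and both spaces are reflexive.

For general $\T$, let $(x_n)_n$ be a normalized block sequence in $X_\T$. By Remark \ref{tree like}, two distinct branches have only finitely many weights in common. So for distinct branches $b_1,\dots,b_R$, \eqref{formula} gives $\sum_\rho|b_\rho(x_n)|^2\leqslant1$ for all large $n$.

Fix $\eta>0$. As long as there is a new branch $b$ with $\limsup|b(x_n)|>\eta$, pass to a subsequence on which $b(x_n)$ converges to a limit of modulus greater than $\eta$. This process stops after at most $\eta^{-2}$ steps. Diagonalizing over $\eta\to0$, we obtain a subsequence on which every branch converges. Then $(x_{2n}-x_{2n-1})_n$ is branch-null, so it has small convex combinations. Thus no block sequence is equivalent to the basis of $\ell_1$, and $X_\T$ does not contain $\ell_1$.

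Finally, every branch defines a bounded functional on $X_\T$, so weakly null block sequences are branch-null. Sequences as in the definition of (D) therefore form a paired sequence after scaling. Proposition \ref{main} shows that \eqref{diagonal} fails.
\end{proof}

\subsection{The space $\X_\uc$}\label{sub uc}
Consider the arc case, with $\T=\T_0$, and let $\Omega'$ be the left half of the circle. We use standard facts on the Hardy spaces $H^p$ of the disc \cite{Du}. For a finitely supported sequence $\Phi$ of $L_2$-functions on the circle, put
\begin{gather*}
N_0(\Phi)=\|\Phi|_\Omega\|,\qquad N_0^*(\Phi)=\|\Phi|_\Omega\|^*,\qquad N_1(\Phi)^2=\sum_n\int_{\Omega'}|\Phi(n)|^2,\\
N=(N_0^2+N_1^2)^{1/2},\qquad N^*=((N_0^*)^2+N_1^2)^{1/2}.
\end{gather*}
On the sequences supported in a fixed finite interval, $N$ and $N^*$ are equivalent to the Hilbert norm, and they are dual to each other under the pairing $\int\Psi\cdot\Phi$. Moreover, $\int|\Psi\cdot\Phi|\leqslant N^*(\Psi)N(\Phi)$. Restriction to an interval and multiplication by a function of modulus at most one are contractive for all these quantities.

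Let $\mathcal{A}$ be the space of finitely supported sequences in $H^2$. For scalar sequences $x,h\in c_{00}$, define
\begin{align*}
\|x\|_\uc&=\inf\{N(\Phi):\Phi\in\mathcal{A},\ \Phi(0)=x\},\\
\|h\|_\uc^*&=\inf\{N^*(\Psi):\Psi\in\mathcal{A},\ \Psi(0)=h\}.
\end{align*}
Here $\Phi(0)$ is the sequence of values at the centre of the disc. These are norms for which the unit vectors are bimonotone. By weak compactness, each infimum is attained by an element supported in any given finite interval that contains the support. We call such an element an \emph{optimal representative}. Let $X_\uc$ and $\X_\uc$ be the completions of $c_{00}$ under $\|\cdot\|_\uc$ and $\|\cdot\|_\uc^*$.

Let $w$ be the analytic function on the disc whose real part is the Poisson integral of $1_\Omega$, with $w(0)=1/2$. It has real Taylor coefficients. For $\rho>0$, the function $\rho^w\in H^\infty$ has modulus $\rho$ on $\Omega$ and modulus $1$ on $\Omega'$. Replacing $\Phi$ by $\rho^{w-1/2}\Phi$, and likewise for $\Psi$, and minimizing over $\rho$, we obtain
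\begin{equation}\label{three lines}
\|\Phi(0)\|_\uc^2\leqslant2N_0(\Phi)N_1(\Phi),\qquad(\|\Psi(0)\|_\uc^*)^2\leqslant2N_0^*(\Psi)N_1(\Psi).
\end{equation}

\begin{prp}\label{uniformly convex}
The spaces $X_\uc$ and $\X_\uc$ are uniformly convex and dual to each other.
\end{prp}

\begin{proof}
Since $\Psi(0)(\Phi(0))=\int\Psi\cdot\Phi$, we have $|h(x)|\leqslant\|h\|_\uc^*\|x\|_\uc$. Conversely, suppose that $h$ is supported in a finite interval $E$ and has norm one as a functional on $X_\uc$. Extend $\Phi\mapsto h(\Phi(0))$ from $(H^2)^E$ to $(L_2)^E$ by the Hahn--Banach theorem. We obtain $\Psi$ with $N^*(\Psi)\leqslant1$ and $\int\Psi(n)\varphi=h(n)\varphi(0)$ for all $\varphi\in H^2$. Taking $\varphi=\zeta^k$, $k\geqslant0$, shows that $\Psi\in\mathcal{A}$ and $\Psi(0)=h$. So $\|\cdot\|_\uc^*$ is the dual norm.

Let $x,y\in c_{00}$ be unit vectors of $X_\uc$, with optimal representatives $\Phi$ and $\Phi'$. By \eqref{three lines}, $N_0=N_1=2^{-1/2}$ on both of them. By \eqref{three lines} and the parallelogram law,
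\[
\Big\|\frac{x+y}2\Big\|_\uc^4+\Big\|\frac{x-y}2\Big\|_\uc^4\leqslant2N_1\Big(\frac{\Phi+\Phi'}2\Big)^2+2N_1\Big(\frac{\Phi-\Phi'}2\Big)^2=1.
\]
The same argument applies to $\X_\uc$. Both spaces are thus uniformly convex, hence reflexive, and the duality follows.
\end{proof}

\begin{prp}\label{Xuc}
The space $\X_\uc$ has property (D).
\end{prp}

\begin{proof}
By reflexivity, only the assertion about \eqref{diagonal} needs proof. Let $x_n$ and $h_n$ be as in the definition of (D). Replace them by $x_n/\|x_n\|_\uc$ and $c\|x_n\|_\uc h_n$, for a small constant $c>0$. This only changes the constant in \eqref{diagonal}, so we may assume that $\|x_n\|_\uc=1$ and $\|h_n\|_\uc^*\leqslant1$.

Let $\Phi_n$, $\Psi_n^0$ and $\Gamma_n$ be optimal representatives of $x_n$, of $h_n$, and of a norm-one functional that takes the value $1$ at $x_n$. We take all of them supported in the $n$-th interval. The $H^1$-function $\Gamma_n\cdot\Phi_n$ has integral $1$ and $L_1$-norm at most $1$. It is therefore non-negative on the circle, and so $\Gamma_n\cdot\Phi_n\equiv1$.

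We first correct $\Psi_n^0$ so that it annihilates $\Phi_n$ pointwise. The function $\varphi_n=\Psi_n^0\cdot\Phi_n$ is in the unit ball of $H^1$, and $\varphi_n(0)=h_n(x_n)=0$. Let $\omega_n$ be the outer function with $|\omega_n|=1/\max\{1,|\varphi_n|\}$ and
\[
\omega_n(0)=\exp\Big(-\int\log^+|\varphi_n|\Big)\geqslant e^{-1}.
\]
Both $\omega_n$ and $\omega_n\varphi_n$ are in the unit ball of $H^\infty$. Hence
\[
\Psi_n=\frac{\omega_n\Psi_n^0-\omega_n\varphi_n\Gamma_n}{2e\,\omega_n(0)}\in\mathcal{A}
\]
satisfies $N^*(\Psi_n)\leqslant1$, $\Psi_n(0)=h_n/(2e)$ and $\Psi_n\cdot\Phi_n=0$.

Since $\T_0$ is well founded, $(\Phi_n|_\Omega,\Psi_n|_\Omega)_n$ is a paired sequence. Given $\e>0$, apply Proposition \ref{main} to it with $\gamma=\frac12\operatorname{Im}w|_\Omega$. Let $(\al_n,\be_n)_{n\in F}$ be the coefficients of the resulting combination $(z,f)$. Define $H^\infty$-functions
\[
\psi_n=(\al_n\be_n)^{1/2}(\al_n/\be_n)^{w/2},\qquad\chi_n=(\al_n\be_n)^{1/2}(\be_n/\al_n)^{w/2}.
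\]
On $\Omega$ they equal $\al_nu(\al_n/\be_n)$ and $\be_nu(\be_n/\al_n)$. On $\Omega'$ both have modulus $(\al_n\be_n)^{1/2}$.

Put $\Phi=\sum\psi_n\Phi_n$ and $\Psi=\sum\chi_n\Psi_n$. Then $\Phi|_\Omega=z$ and $\Psi|_\Omega=f$. Since the supports are disjoint and $\sum\al_n\be_n\leqslant1$, we have $N_1(\Phi)\leqslant1$ and $N_1(\Psi)\leqslant1$. By \eqref{three lines},
\[
\Big\|\sum\psi_n(0)x_n\Big\|_\uc\leqslant\sqrt{2\e},\qquad\Big\|\sum\chi_n(0)h_n\Big\|_\uc^*\leqslant4e.
\]
On the other hand, $\sum\psi_n(0)\chi_n(0)=\sum\al_n\be_n=1/120$. As $\e$ is arbitrary, \eqref{diagonal} fails.
\end{proof}

\section{Operators on subspaces and quotients}\label{sec operators}

In the next three statements, $\X$ is a space with property (D), $Y$ is a subspace of $\X$, and $Z$ is a subspace of $\X^*$. A bounded bilinear form on $Y\times Z$ is \emph{compact} if the associated operator $Y\to Z^*$ is compact. Neither $\X$ nor $\X^*$ contains $\ell_1$. By Rosenthal's theorem \cite{R}, every bounded sequence in either space therefore has a weakly Cauchy subsequence.

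\begin{lem}\label{noncompact}
If a bounded bilinear form $B$ on $Y\times Z$ is not compact, then there are weakly null sequences $(h_n)_n$ in $Y$ and $(x_n)_n$ in $Z$ such that $B(h_n,x_n)$ has a non-zero limit.
\end{lem}

\begin{proof}
Taking differences of a weakly Cauchy sequence with separated images, we find $\de>0$, a weakly null sequence $(h_n)_n$ in $Y$, and unit vectors $x_n\in Z$ with $|B(h_n,x_n)|>\de$. We may assume that $(x_n)_n$ is weakly Cauchy. Choose increasing $m_n$ with $|B(h_{m_n},x_n)|<\de/2$. A subsequence of $(h_{m_n},x_{m_n}-x_n)_n$ is as required.
\end{proof}

\begin{lem}\label{perturb}
Let $(h_n)_n$ in $\X$ and $(x_n)_n$ in $\X^*$ be seminormalized and weakly null, with $h_n(x_n)\to c$. After passing to a subsequence, they are equivalent to sequences $(\tilde h_n)_n$ and $(\tilde x_n)_n$, supported in the same successive finite intervals, such that $\tilde h_n(\tilde x_n)=c$ and
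\[
\sum_n\big(\|h_n-\tilde h_n\|+\|x_n-\tilde x_n\|\big)<\infty.
\]
\end{lem}

\begin{proof}
Truncate both sequences simultaneously by a sliding hump argument. To arrange $\tilde h_n(\tilde x_n)=c$, add to $\tilde h_n$ a small multiple of a unit vector that norms $\tilde x_n$ and is supported in the same interval. The errors can be made to decrease as fast as we wish, so the principle of small perturbations gives the equivalence.
\end{proof}

\begin{thm}\label{forms}
For every bounded bilinear form $B$ on $Y\times Z$ there is $\la\in\K$ such that the form $B(h,x)-\la h(x)$ is compact.
\end{thm}

\begin{proof}
Let $\Lambda\subset\K^2$ be the set of all limits of $(h_n(x_n),B(h_n,x_n))$, where $(h_n)_n$ and $(x_n)_n$ are weakly null sequences in $Y$ and $Z$. This is a linear subspace. Indeed, given two such pairs of sequences, replace the second by a subsequence so sparse that the four mixed terms tend to zero, and add them.

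Suppose that $(0,1)\in\Lambda$. The corresponding sequences may be assumed seminormalized. Since they are weakly null, we can pass to a subsequence so that
\[
\sum_{n,m}|B(h_n,x_m)-\de_{nm}|<\infty
\]
and the conclusion of Lemma \ref{perturb} holds with $c=0$. For some constant $C_0$ we then have
\[
\Big|\sum a_nb_n\Big|\leqslant\|B\|\Big\|\sum a_nx_n\Big\|\,\Big\|\sum b_nh_n\Big\|+C_0\max|a_n|\max|b_n|.
\]
The coefficients with respect to a seminormalized basic sequence are dominated by the norm. So \eqref{diagonal} holds for $(\tilde x_n)_n$ and $(\tilde h_n)_n$, contradicting (D).

Hence $\Lambda\subset\{(a,\la a):a\in\K\}$ for some $\la$. By Lemma \ref{noncompact}, the form $B(h,x)-\la h(x)$ is compact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{a}]
Part (i) is Proposition \ref{uniformly convex}. We prove the rest for any $\X$ with property (D); by Proposition \ref{Xuc} this includes $\X_\uc$.

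For (ii), let $Z=(Y')^\perp=(\X/Y')^*$, and apply Theorem \ref{forms} to $B(h,x)=x(Th)$. The operator associated with $B(h,x)-\la h(x)$ is $T-\la Q|_Y$, followed by the canonical embedding into the bidual. So $T-\la Q|_Y$ is compact.

For (iii), let $Y'\subset Y$ and let $S$ be an operator on $Y/Y'$. By (ii), $(S-\la I)Q|_Y$ is compact for some $\la$. Since $Q|_Y$ is a quotient map onto $Y/Y'$, the operator $S-\la I$ is compact. A projection of infinite rank and corank does not have this form, and subspaces of subquotients are subquotients. This gives the HI property.

For (iv), a non-scalar operator $\la I+S$ with $S$ compact has the same commutant as $S\neq0$. A non-zero compact operator on an infinite dimensional space has a non-trivial closed hyperinvariant subspace, by \cite{Lo} in the complex case and \cite{Hk} in the real case.

Finally, $\X_\uc$ is reflexive, and (D) is symmetric for a reflexive space and its dual. So the same conclusions hold for $X_\uc$.
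\end{proof}

\begin{proof}[Proof of Theorem \ref{b}]
Take $\T=\U$ in the scalar case. By Proposition \ref{XT}, $\X_\U$ has property (D), so (ii) has just been proved. For (iii), given $T:Z\to\X_\U^*$, apply Theorem \ref{forms} with $Y=\X_\U$ and $B(h,x)=h(Tx)$. Then $T$ minus $\la$ times the inclusion is a restriction of the adjoint of a compact operator.

It remains to show that an infinite dimensional subquotient $Y/Y'$ is not reflexive. The form $h(x)$ on $Y\times(Y')^\perp$ is not compact. By Lemmas \ref{noncompact} and \ref{perturb} and scaling, there are sequences $(h_n)_n$ in $Y$ and $(x_n)_n$ in $(Y')^\perp$ that are summable perturbations of a seminormalized paired sequence $(\tilde x_n,\tilde h_n)_n$ with $\tilde h_n(\tilde x_n)=c\neq0$.

Apply Lemma \ref{pairs} and Remark \ref{dense} infinitely many times, choosing each new weight by means of $\sigma$. Since $\T=\U$, this produces a branch $\sum f_k$ and successive combinations $(z_k,g_k)$ of mass $1/120$, with $\|z_k\|\leqslant10$ and $\|f_k-g_k\|^*\leqslant2^{-k}$. Thus
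\[
\sup_d\Big\|\sum_{k\leqslant d}g_k\Big\|^*\leqslant2,\qquad g_k(z_l)=\frac c{120}\de_{kl}.
\]

Let $g_k'\in Y$ and $z_k'\in(Y')^\perp$ be the same linear combinations of the $h_n$ and the $x_n$. The coefficients are uniformly bounded. Hence $\|z_k-z_k'\|\to0$, and $v=\sum_k(g_k'-g_k)$ converges absolutely in $\X_\U$. In particular, $(z_l')_l$ is weak$^*$ null and the sums $\sum_{k\leqslant d}g_k'$ are bounded.

If $Y/Y'$ were reflexive, the images of these sums would have a weak cluster point $y+Y'$. Evaluating $z_l'$ at it gives
\[
\Big|z_l'(y)-\frac c{120}\Big|\leqslant2\|z_l-z_l'\|+|z_l'(v)|\longrightarrow0.
\]
This contradicts $z_l'(y)\to0$.
\end{proof}

For the corollary we use Szankowski's theorem (\cite{Sz}, \cite[Section 1.g]{LT}): a Banach space that fails to have type $p$ for some $p<2$ has a subspace without the compact approximation property. It was applied to the spaces of \cite{AM1} and \cite{AM2}, for a different purpose, in \cite{AABB}. The last step below is Kalton's criterion for weak convergence of compact operators \cite{K}.

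\begin{proof}[Proof of Corollary \ref{c}]
Let $F\in\Sc_1$, and let $\Psi=\sum_{n\in F}\pm e_n$ be regarded as a sequence of constant functions. Since $\frac12\Psi|_\Omega\in W_1$, we have $N_0^*(\Psi)\leqslant2$. Also $N_1(\Psi)\leqslant(\#F)^{1/2}$. By \eqref{three lines}, $\|\sum_{n\in F}\pm e_n\|_\uc^*\leqslant2(\#F)^{1/4}$. Hence $\|\sum_{n\in F}\pm e_n\|_\uc\geqslant\frac12(\#F)^{3/4}$ for all signs, while $\|e_n\|_\uc\leqslant1$. So $X_\uc$ has no type greater than $4/3$, and it has a subspace $Y$ without the compact approximation property.

By Theorem \ref{a}, the space $\mathcal{K}(Y)$ of compact operators has codimension one in $\mathcal{L}(Y)$. It suffices to prove that $\mathcal{K}(Y)$ is reflexive. Let $(S_n)_n$ be a bounded sequence in it. Since $Y$ is separable and reflexive, we may assume that $(S_n)_n$ converges in the weak operator topology to some $\la I+S$ with $S$ compact.

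If $\la\neq0$, then $I$ is in the weak operator closure of a bounded convex set of compact operators, and hence in its strong closure. This gives $Y$ the compact approximation property. So $\la=0$.

Regard $\mathcal{K}(Y)$ as a subspace of $C(B_Y\times B_{Y^*})$, where the balls carry their weak topologies. By dominated convergence, $S_n\to S$ weakly. By the Eberlein--\v{S}mulian theorem, $\mathcal{K}(Y)$ is reflexive.
\end{proof}

\end{document}
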